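\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\EL}{\operatorname{E}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step \textnormal{#1.} #2} \ignorespaces}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{standing}[thm]{Standing assumptions}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\renewcommand{\thesubsection}{\S\thesection\Alph{subsection}}

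\begin{document}

\title[Cocycle superrigidity for universal lattices]
{Cocycle superrigidity for ergodic actions \\ of universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $R$ be a finitely generated ring, let $n\ge3$, and let $\Gamma=\EL_n(R)$ be the group generated by the elementary matrices. For example, $\Gamma$ may be a universal lattice $\SL_n(\integer[x_1,\dots,x_k])$. We prove that every integrable cocycle $\Gamma\times X\to\GL_d(\real)$ over an ergodic probability-preserving action is cohomologous to the product of a homomorphism and a commuting cocycle with values in a compact group. This solves a problem of D.~Fisher for real targets. We do not assume that any proper subgroup is ergodic, and we make no assumption on the Zariski hull. As an application, we bound from below the dimension of a closed manifold on which $\Gamma$ has an infinite, smooth, measure-preserving action.
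\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}[{cf.~\cite[\S4.2]{Z}}]
Let $\Gamma$ be a countable group. A \emph{$\Gamma$-space} is a standard Borel probability space $(X,\mu)$ with a measure-preserving action of~$\Gamma$. A \emph{cocycle} is a Borel map $\alpha\colon\Gamma\times X\to\GL_d(\real)$ with
$$\alpha(\gamma\delta,x)=\alpha(\gamma,\delta x)\,\alpha(\delta,x)\qquad\text{a.e.}$$
The cocycles \emph{cohomologous} to~$\alpha$ are those of the form
$$\beta(\gamma,x)=\phi(\gamma x)^{-1}\alpha(\gamma,x)\,\phi(x),$$
with $\phi\colon X\to\GL_d(\real)$ Borel. We call $\alpha$ \emph{integrable} if $\log^+\|\alpha(\gamma,\cdot)\|$ is in $L^1(X)$ for each~$\gamma$.
\end{defn}

One can manufacture a cocycle by multiplying a homomorphism by a commuting cocycle into a compact group. Over $\SL_n(\integer)$, this accounts for all integrable cocycles.

\begin{thm}[{Zimmer \cite{Z}, Fisher--Margulis \cite[\S1]{FM}}]\label{FM}
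Let $n\ge3$, let $X$ be an ergodic $\SL_n(\integer)$-space, and let $\alpha\colon\SL_n(\integer)\times X\to\GL_d(\real)$ be an integrable cocycle. There exist
\begin{itemize}
\item a continuous homomorphism $\sigma\colon\SL_n(\real)\to\GL_d(\real)$, and
\item a compact subgroup $K$ of the centralizer of the image of~$\sigma$,
\end{itemize}
such that $\alpha$ is cohomologous to a cocycle $\beta$ with $\beta(\gamma,x)\in\sigma(\gamma)K$ a.e.
\end{thm}

\begin{defn}
Let $R$ be an associative ring with~$1$, and let $n\ge3$. The \emph{Steinberg group} $\St_n(R)$ has generators $e_{ij}(r)$, for $1\le i\ne j\le n$ and $r\in R$, and relations
\begin{align*}
e_{ij}(r)\,e_{ij}(s)&=e_{ij}(r+s),\\
[e_{ij}(r),e_{kl}(s)]&=1&&(j\ne k,\ i\ne l),\\
[e_{ij}(r),e_{jk}(s)]&=e_{ik}(rs)&&(i\ne k),
\end{align*}
where $[a,b]=aba^{-1}b^{-1}$. It maps onto the subgroup $\EL_n(R)$ of $\GL_n(R)$ generated by the elementary matrices. For $R=\integer[x_1,\dots,x_k]$ we have $\EL_n(R)=\SL_n(R)$ \cite{Su}, and this group is called a \emph{universal lattice}.
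\end{defn}

In his survey of the Zimmer program, D.~Fisher \cite[\S12]{F} posed the problem of proving cocycle superrigidity for universal lattices. The classical proofs do not apply, because they induce to an ambient semisimple group. We solve the problem for real targets, over every finitely generated ring, commutative or not. It turns out that a single elementary matrix decides whether a cocycle is superrigid.

\begin{defn}\label{tame-def}
An element $\gamma$ is \emph{tame} for~$\alpha$ if there is a Borel map $N$ from~$X$ to the nilpotent $d\times d$ matrices, such that
\begin{itemize}
\item $\alpha(\gamma,x)N(x)=N(\gamma x)\alpha(\gamma,x)$ a.e., and
\item the functions $x\mapsto\alpha(\gamma^k,x)\exp(-kN(x))$, for $k\in\integer$, are bounded in probability.
\end{itemize}
\end{defn}

\begin{thm}\label{main}
Assume
\begin{itemize}
\item $R$ is a finitely generated ring, and $n\ge3$;
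\item $\Gamma$ is $\EL_n(R)$ or $\St_n(R)$;
\item $X$ is an ergodic $\Gamma$-space;
\item $\alpha\colon\Gamma\times X\to\GL_d(\real)$ is a cocycle; and
\item $e_{12}(1)$ is tame for~$\alpha$.
\end{itemize}
Then there exist
\begin{itemize}
\item a homomorphism $\sigma\colon\Gamma\to\GL_d(\real)$ that takes every $e_{ij}(r)$ to a unipotent matrix, and
\item a compact subgroup $K$ of the centralizer of $\sigma(\Gamma)$,
\end{itemize}
such that $\alpha$ is cohomologous to a cocycle $\beta$ with $\beta(\gamma,x)\in\sigma(\gamma)K$ a.e.
\end{thm}

Tameness of $e_{12}(1)$ is clearly necessary for the conclusion. For integrable cocycles it follows from Theorem~\ref{FM}.

\begin{cor}\label{main-cor}
Assume
\begin{itemize}
\item $R$ is a finitely generated ring, and $n\ge3$;
\item $\Gamma$ is a subgroup of finite index in $\EL_n(R)$;
\item $X$ is an ergodic $\Gamma$-space; and
\item $\alpha\colon\Gamma\times X\to\GL_d(\real)$ is an integrable cocycle.
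\end{itemize}
Then the conclusion of Theorem~\ref{main} holds, with $\sigma$ defined on all of $\EL_n(R)$.
\end{cor}

Together with a theorem from a recent preprint of H.~Lee and N.~Miller \cite{LM}, this gives the analogue of Zimmer's volume-preserving conjecture for these groups.

\begin{defn}
Let $m(R)$ be the least $m\ge1$ for which there is a unital homomorphism $R\to M_m(\real)$. If there is none, let $m(R)=\infty$.
\end{defn}

\begin{cor}\label{manifold}
Let $\Gamma$ be as in Corollary~\ref{main-cor}, and let $M$ be a closed, connected manifold with $\dim M<n\cdot m(R)$. Every $C^\infty$ action of~$\Gamma$ on~$M$ that preserves a Borel probability measure factors through a finite group.
\end{cor}

\begin{rem}
If $\Gamma=\EL_n(R)$, the proof of Corollary~\ref{main-cor} uses integrability only on the image of $\SL_n(\integer)$. If $R$ has positive characteristic, then $e_{12}(1)$ has finite order, so Theorem~\ref{main} shows that \emph{every} cocycle is cohomologous to one into a compact group. Finite generation cannot be omitted: $\SL_n(\overline{\mathbb F}_p)$ is amenable, so its free ergodic actions have unbounded cocycles. We do not treat non-archimedean targets.

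The bound in Corollary~\ref{manifold} is sharp whenever $R$ acts unitally on $\integer^{m(R)}$, since $\Gamma$ then acts on a torus of dimension $n\cdot m(R)$. Whenever $m(R)$ is finite, $\Gamma$ acts with infinite image on the compact quotients of $\SL_{n\cdot m(R)}(\real)$. So $\Gamma$ has an infinite, smooth, volume-preserving action on some closed, connected manifold if and only if $m(R)<\infty$. For example, there is no such action if $R$ is the Weyl algebra $\integer\langle x,y\rangle/(xy-yx-1)$. For $R=\integer$, Corollary~\ref{manifold} is due to Brown, Fisher and Hurtado \cite{BFH} in the volume-preserving case, and to Lee and Miller in general.
\end{rem}

Finite-dimensional representations of these groups were studied by Shenfeld \cite{She}, Kassabov and Sapir \cite{KS}, and I.~Rapinchuk \cite{Ra}. The closest earlier result on cocycles is a theorem of Bader and Furman \cite[Thm.~1.3]{BF} for groups generated by successively commuting subgroups. It requires a mixing action, and a cocycle that is Zariski dense in a simple group.

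Our strategy comes from D.~Witte's theorem \cite[Thm.~1.4]{W} on non-semisimple Lie groups. He starts from superrigidity on an ergodic Levi subgroup, and spreads it over the radical one commutator at a time, using the Borel Density Theorem at each step \cite[Cor.~2.9 and Lem.~3.9]{W}. Here $\SL_n(\integer)$ plays the part of the Levi subgroup, and Lemma~\ref{BDT} is the form of Borel density that we use. The new difficulty is that $\SL_n(\integer)$ need not be ergodic, even when $X$ is a finite quotient of~$\Gamma$. Also, Witte's method leaves us with a cocycle that is bounded on each elementary matrix separately, and most of our work is to show that it is bounded on~$\Gamma$. For this we borrow iterated differences of cocycles from Host and Kra \cite{HK}, and a minimization argument from Shalom \cite{Sh} and Mimura \cite{Mi}.

Section~\ref{prelims} sets up the language. Section~\ref{elliptic} proves Theorem~\ref{main} in the case where $\sigma$ is to be trivial. Section~\ref{remaining} constructs~$\sigma$ in general, and then derives the corollaries.

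\section{Preliminaries}\label{prelims}

\begin{standing}
In this section $\Delta$ is a countable group, and $(X,\mu)$ is a $\Delta$-space that need not be ergodic. Null sets are ignored. An \emph{extension} of~$X$ is a $\Delta$-space with an equivariant, measure-preserving map to~$X$.
\end{standing}

\begin{defn}
A \emph{bundle} is a measurable family $E=(E_x)_{x\in X}$ of real vector spaces of bounded, but not necessarily constant, dimension. An \emph{automorphism} of~$E$ is a measure-preserving automorphism $t$ of~$X$, together with a measurable family of linear isomorphisms $E_x\to E_{tx}$. It acts on the measurable sections of~$E$ and, by conjugation, on those of $\End E$. A \emph{$\Delta$-bundle} is a bundle on which $\Delta$ acts by automorphisms. Thus a cocycle makes $X\times\real^d$ into a $\Delta$-bundle, and a change of frame replaces the cocycle with a cohomologous one.

A family $\mathcal V$ of sections is \emph{tight} if
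$$\sup_{v\in\mathcal V}\mu\{\,|v|>s\,\}\to0\qquad\text{as } s\to\infty.$$
This does not depend on the choice of measurable norms on the fibers. Sums and products of tight families are tight.
\end{defn}

\begin{lem}\label{bdd}
Let $E$ be a $\Delta$-bundle.
\begin{enumerate}
\item The sections $v$ for which $\Delta v$ is tight are precisely the sections of a subbundle $E[\Delta]$.
\item If $\mathcal V$ is a tight family of sections of $E[\Delta]$, then $\Delta\mathcal V$ is tight.
\item $T\,E[\Delta]=E[T\Delta T^{-1}]$ for every automorphism~$T$ of~$E$.
\item If $\Delta_1,\Delta_2$ are commuting groups of automorphisms, then $E[\Delta_1\Delta_2]=E[\Delta_1]\cap E[\Delta_2]$.
\end{enumerate}
\end{lem}

\begin{proof}
For a measurable function~$h$ we have $\gamma(hv)=(\gamma h)(\gamma v)$, and all the $\gamma h$ have the same distribution. So the sections in~(1) form a module over the measurable functions. The module is closed under piecing together along a countable partition, because the result agrees with a finite piecing off a set of small measure. Any such module consists of the sections of a subbundle. For~(2), expand in an orthonormal frame of $E[\Delta]$. Part~(3) holds because $T$ takes tight families to tight families. For~(4), note that $\Delta_2$ preserves $E[\Delta_1]$, and apply~(2) to $\mathcal V=\Delta_2v$.
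\end{proof}

\begin{defn}
We say $\Delta$ is \emph{bounded} on~$E$ if $E[\Delta]=E$. This holds if and only if it holds for the pullback of~$E$ to any given extension. An automorphism is \emph{elliptic} if the group it generates is bounded.

An automorphism $T$ is \emph{tame} if $T=\exp(N)S$, where $N$ is a nilpotent section of $\End E$, and $S$ is an elliptic automorphism that commutes with~$N$. This agrees with Definition~\ref{tame-def}. In this case $T$ is also tame on $\End E$, with $\ad N$ in place of~$N$.
\end{defn}

\begin{lem}[{cf.~\cite[Cor.~2.9]{W}}]\label{BDT}
Let $T=\exp(N)S$ be tame.
\begin{enumerate}
\item If $v$ is a section, and $w=Tv-v$ is fixed by~$T$, then $Nv=w$.
\item $N$ is determined by~$T$, so we may denote it $N_T$.
\item If $T'$ is tame and commutes with~$T$, then $[N_T,N_{T'}]=0$, and $TT'$ is tame, with $N_{TT'}=N_T+N_{T'}$.
\end{enumerate}
\end{lem}

\begin{proof}
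A polynomial in $k\in\integer$, with sections as coefficients, has a tight set of values only if it is constant.

(1) The family $\exp(kN)w=S^{-k}w$ is tight, so $Nw=0$, and hence $Sw=w$. From $T^kv=v+kw$ we now get $\exp(kN)v-kw=S^{-k}v$, which is tight. So the linear coefficient $Nv-w$ vanishes.

(2) If also $T=\exp(N')S'$, then $\exp(-kN')\exp(kN)=S'^{\,k}S^{-k}$ is a tight family of sections of $\End E$, by \ref{bdd}(2). So $N=N'$.

(3) By~(2), $T'$ commutes with $N_T$, and $T$ commutes with $N_{T'}$. Applying~(1) on $\End E$ gives $[N_T,N_{T'}]=0$. So the two elliptic parts commute with each other, and with $N_T$ and $N_{T'}$. Their product is elliptic by \ref{bdd}(4).
\end{proof}

\begin{defn}
A \emph{real cocycle} is a map $c$ from~$\Delta$ to the measurable functions on~$X$, with $c(ab)=c(a)+a\,c(b)$. It is \emph{tight on} a subgroup $B$ if $c(B)$ is tight. It is a \emph{coboundary} if $c(a)=h-ah$ for some function~$h$.

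Suppose a cocycle takes values in a Lie group $H$ that acts continuously on a locally compact, second countable space~$Y$. Then $\Delta$ acts on $X\times Y$. A \emph{measure over~$\mu$} is a probability measure on $X\times Y$ that projects to~$\mu$. We topologize these measures by the test functions $f(x)g(y)$, with $f$ bounded measurable and $g$ bounded continuous. Then $\Delta$ acts continuously, and any sequence whose projections to~$Y$ are tight has a convergent subsequence.
\end{defn}

\begin{lem}\label{amenable}
Assume $\Delta$ is amenable.
\begin{enumerate}
\item If $Y$ is compact, or the distributions of the cocycle form a tight family of measures on~$H$, then $X\times Y$ has an invariant measure over~$\mu$.
\item If $\Delta$ is bounded on a bundle $E$ of constant dimension, then $E$ has a $\Delta$-invariant frame over some extension of~$X$.
\item \textnormal{(cf.~\cite{MS})} Every tight real cocycle is a coboundary.
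\end{enumerate}
\end{lem}

\begin{proof}
For~(1), average $\mu\times\delta_y$ over F\o lner sets. For~(2), take $Y=H=\GL_d(\real)$; the extension is the frame bundle. For~(3), take $Y=H=\real$, and use the midpoint of the interval of medians of each fiber measure.
\end{proof}

\begin{thm}[{Kassabov \cite{Ka}, Ershov--Jaikin-Zapirain \cite{EJ}}]\label{T}
Let $R$ be a finitely generated ring.
\begin{enumerate}
\item $\St_n(R)$ has Kazhdan's property $(T)$ for $n\ge3$.
\item Let the free product of two copies of $(R,+)$ act on $R^2$ by upper and lower elementary matrices, and put $P=(R*R)\ltimes R^2$. For each $\epsilon>0$, there are $\delta>0$ and a finite set $F\subset P$ with the following property. In any unitary representation of~$P$, a unit vector that is moved less than~$\delta$ by each element of~$F$ is moved less than~$\epsilon$ by each element of~$R^2$. \qed
\end{enumerate}
\end{thm}

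\begin{cor}\label{relT}
Every real cocycle $c$ of~$P$, over any $P$-space, is tight on~$R^2$.
\end{cor}

\begin{proof}
Apply \ref{T}(2) to the vector~$1$ in the representation $h\mapsto e^{itc(g)}\,gh$ on $L^2$. This gives $t_0>0$ with $\|e^{itc(a)}-1\|_2\le\epsilon$ for all $a\in R^2$ and $0\le t\le t_0$. Averaging the square over~$t$ gives $\mu\{\,|c(a)|\ge2/t_0\,\}\le\epsilon^2$.
\end{proof}

We also use the standard theory of the Zariski hull, from \cite[\S\S3.2, 5.2, 9.1, 9.2]{Z}.

\begin{thm}[Zimmer]\label{hull}
Assume $X$ is ergodic, and $\kappa$ is a cocycle into a real algebraic group.
\begin{enumerate}
\item Up to cohomology, $\kappa$ takes values in an algebraic subgroup $H$ in which it is \emph{Zariski dense}, meaning that it is not cohomologous to a cocycle into a proper algebraic subgroup. Over a finite ergodic extension, it is cohomologous to a cocycle that is Zariski dense in the Zariski identity component of~$H$.
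\item If $H$ acts on a variety, or on the probability measures on a flag manifold of~$H$, then the orbits are locally closed. Hence any equivariant map from~$X$ to such a space becomes constant after a change of frame, and $\kappa$ then takes values in the stabilizer of the constant.
\item If $H$ is noncompact, Zariski connected and simple, and $Q$ is a proper parabolic subgroup, then no probability measure on $H/Q$ has a Zariski dense stabilizer.
\item If $\Delta$ has property $(T)$ and $H$ is amenable, then $\kappa$ is cohomologous to a cocycle into a compact subgroup of~$H$. \qed
\end{enumerate}
\end{thm}

\begin{cor}\label{nomeasure}
Assume $X$ is ergodic, and $\kappa$ is Zariski dense in a noncompact, Zariski connected, adjoint, simple group~$H$. Let $\overline Y=Y\cup\partial Y$ be the visual compactification of the symmetric space of~$H$. Then $X\times\overline Y$ has no invariant measure over~$\mu$.
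\end{cor}

\begin{proof}
Each point of $\overline Y$ determines, equivariantly, a probability measure on one of the finitely many flag manifolds $H/Q$, with $Q$ proper. For $y\in Y$, take the measure on the full flag manifold that is invariant under the stabilizer of~$y$. For $y\in\partial Y$, take the point mass at the stabilizer of~$y$. An invariant measure over~$\mu$ would therefore give an equivariant map from~$X$ to the probability measures on some $H/Q$. This contradicts \ref{hull}(2) and~(3).
\end{proof}

\section{Proof of Theorem~\ref{main} (The Elliptic Case)}\label{elliptic}

In this section, $R$ is a finitely generated ring, $\Gamma=\St_n(R)$ with $n\ge3$, and $X$ is a $\Gamma$-space. Our goal is Corollary~\ref{compact}.

\begin{assump}\label{ell}
$E$ is a $\Gamma$-bundle on which every $e_{ij}(r)$ is elliptic, and $d$ is a bound on the dimensions of the bundles under discussion. In \ref{general} we reduce the general case to this one.
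\end{assump}

\begin{notation}
Let $U_{ij}=\{\,e_{ij}(r)\mid r\in R\,\}$, $A=U_{12}U_{13}\cong R^2$, and $P=\langle A,U_{23},U_{32}\rangle$. Then $A$ is normal in~$P$, and Corollary~\ref{relT} (for the opposite ring) shows that every real cocycle of~$P$ is tight on~$A$. For $f\in R$, let
$$A_f=e_{23}(f)^{-1}\,U_{12}\,e_{23}(f)=\{\,e_{12}(r)\,e_{13}(rf)\mid r\in R\,\}\subset A.$$
\end{notation}

Every finitely generated subgroup of~$A$ is bounded on~$E$, by \ref{bdd}(4). However, $A$ itself is usually not finitely generated. We first show that $E[A]$ is at least nonzero.

\begin{prop}\label{nonzero}
If $F$ is any $P$-bundle, then $F[A]$ is nonzero wherever $F$ is.
\end{prop}

\begin{proof}
We may assume $F$ has constant, positive dimension.

\step{1}{There is a $P$-equivariant family of finite sets $\mathcal W(x)$ of independent subspaces of~$F_x$.}
Let $Z$ be a nonempty set of lines in~$F_x$. A \emph{splitting} of~$Z$ is a decomposition of its span as a direct sum of nonzero subspaces, such that each line of~$Z$ lies in one summand. Any two splittings have a common refinement. So there is a finest one, whose summands we call the \emph{components} of~$Z$. Put
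$$\iota(Z)=d\cdot\dim(\operatorname{span}Z)-(\text{number of components of~$Z$}).$$
If $Z\subset Z'$, then $\iota(Z)\le\iota(Z')$, with equality only if $Z$ and $Z'$ have the same components.

By \ref{amenable}(1), the projective bundle of~$F$ has $A$-invariant measures $\nu$ over~$\mu$. Choose one that maximizes $\int\iota(\supp\nu_x)\,d\mu(x)$. The maximum is attained by a countable convex combination of a maximizing sequence. Let $\mathcal W(x)$ be the set of components of $\supp\nu_x$. For $g\in P$, the measure $g\nu$ is also $A$-invariant and maximizing. By comparing both measures with $(\nu+g\nu)/2$, we see that their supports have the same components a.e. So $\mathcal W$ is equivariant.

\step{2}{The determinant is tight on~$A$.}
Let $X'=\{\,(x,W)\mid W\in\mathcal W(x)\,\}$, with normalized counting measure on the fibers. This is a $P$-space, and it carries a $P$-bundle $\mathbf W$ whose fiber at $(x,W)$ is~$W$. The logarithm of the absolute value of the determinant on~$\mathbf W$ is a real cocycle $\lambda$ of~$P$, so it is tight on~$A$.

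\step{3}{$A$ is bounded on~$\mathbf W$.}
Over $(x,W)$, choose lines $L_1,L_2,\dots$ independently, according to $\nu_x$ conditioned on the lines in~$W$. This defines an extension $\widehat X$ of the $A$-space~$X'$. Almost surely, the $L_j$ are dense in the support of the conditioned measure, so their only component is~$W$.

Let $k=\dim W$. Select lines $M_1,\dots,M_k$ from the sequence greedily, so that $W=\bigoplus_p M_p$. Join $p$ to~$q$ if some $L_j$ projects nontrivially to both $M_p$ and~$M_q$. The first such $L_j$ determines an isomorphism $M_p\to M_q$. The graph is connected, because $W$ is the only component. Using its first spanning tree, we identify every $M_p$ with~$M_1$.

All these choices depend only on the linear relations among the~$L_j$, so they are $A$-equivariant. Hence $\mathbf W\cong M_1^{\oplus k}$ as $A$-bundles over~$\widehat X$. The logarithmic dilation of the line bundle $M_1$ therefore differs from $\lambda/k$ by a coboundary, so it is tight. Thus $A$ is bounded on~$\mathbf W$.

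\medskip
The fibers of $X'\to X$ have at most $d$ points, so it follows that $F[A]_x$ contains every member of $\mathcal W(x)$.
\end{proof}

\begin{cor}\label{meets}
If $W$ is an $A$-invariant subbundle of a $P$-bundle~$F$, then $W\cap F[A]$ is nonzero wherever $W$ is.
\end{cor}

\begin{proof}
Define $P$-invariant subbundles by $F_0=0$ and $F_{i+1}/F_i=(F/F_i)[A]$. By the proposition, $F_d=F$. On the $A$-invariant set where $i$ is the least index with $W\cap F_i\ne0$, this intersection embeds equivariantly in $F_i/F_{i-1}$. So $A$ is bounded on it.
\end{proof}

Next we show that $E[U_{12}]=E[A]$. The idea is that $U_{12}$ has many conjugates $A_f$, and most pairs of them nearly generate~$A$, while the corresponding subspaces of a fiber of~$E$ must satisfy linear relations.

\begin{notation}\label{omega}
Fix a nonempty finite set of generators of the ring~$R$, and an integer $\ell\ge1$. Let $\Omega$ be the collection of all sets of words of length at most~$\ell$ in the generators. For $\omega\in\Omega$, let $f_\omega\in R$ be the sum of the words in~$\omega$, and write $A_\omega$ for $A_{f_\omega}$. Call $T\subset\Omega$ \emph{small} if $|T|\le2^{-\ell}|\Omega|$, and \emph{large} otherwise.
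\end{notation}

\begin{lem}\label{ring}
If $S\subset\Omega$ is large, and $A_S$ is the product of the $A_\omega$ for $\omega\in S$, then $A/A_S$ is finitely generated.
\end{lem}

\begin{proof}
Fix $\omega_1\in S$, and let $J$ be the left ideal generated by the elements $f_\omega-f_{\omega_1}$, for $\omega\in S$. Then $A_S$ contains $A_{\omega_1}$ and $e_{13}(J)$, so $A/A_S$ is a quotient of the additive group $R/J$. Suppose $R/J$ is not finitely generated.

Let $R_j$ be the additive span of the words of length at most~$j$, including the empty word. If $R_j\subset R_{j-1}+J$, then $R_{j-1}+J$ is a left ideal that contains~$1$, so $R/J$ is finitely generated. Hence, for $1\le j\le\ell$, some word $w_j$ of length~$j$ is not in $R_{j-1}+J$. The $2^\ell$ subsums of $w_1+\dots+w_\ell$ are then distinct modulo~$J$. Therefore, for each coset of~$J$, the set of $\omega$ with $f_\omega$ in that coset is small. But $f_\omega\in f_{\omega_1}+J$ for all $\omega\in S$, which is a contradiction.
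\end{proof}

\begin{defn}
Let $c$ be a real cocycle of~$A$. A list $(B_1,\dots,B_m)$ of subgroups of~$A$ \emph{kills}~$c$ if the functions
$$(1-b_1)\cdots(1-b_m)\,c(a)\qquad(a\in A,\ b_i\in B_i)$$
form a tight family. The order of the list is irrelevant, and lengthening a list preserves this property. We also have the following two rules.
\begin{itemize}
\item If $c$ is tight on~$B$, then $(B)$ kills~$c$, because $(1-b)c(a)=(1-a)c(b)$.
\item If $(B,B_2,\dots,B_m)$ and $(B',B_2,\dots,B_m)$ kill~$c$, then so does $(BB',B_2,\dots,B_m)$, because $1-bb'=(1-b)+b(1-b')$.
\end{itemize}
\end{defn}

\begin{lem}\label{differences}
Let $c$ be a real cocycle over an ergodic $A$-space. If $c$ is tight on every cyclic subgroup, and is killed by $(A,\dots,A)$, then $c$ is tight.
\end{lem}

\begin{proof}
Let $\epsilon<1/3$. Suppose first that $\mu\{\,|(1-b)c(a)|>s\,\}\le\epsilon$ for all $a,b\in A$. Average over~$b$. The mean ergodic theorem shows that two independent samples of $c(a)$ differ by more than~$s$ with probability at most~$\epsilon$. So there is a number $M(a)$ with
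$$\mu\{\,|c(a)-M(a)|>s\,\}\le\epsilon.$$
Since $c(a^2)=c(a)+a\,c(a)$ and $3\epsilon<1$, we have $|M(a^2)-2M(a)|\le3s$. Hence $|2^{-j}M(a^{2^j})-M(a)|\le3s$ for all~$j$. The numbers $M(a^{2^j})$ are bounded, because $c$ is tight on $\langle a\rangle$. So $|M(a)|\le3s$, and therefore $\mu\{\,|c(a)|>4s\,\}\le\epsilon$.

In general, choose $s$ so that each $m$-fold difference of~$c$ exceeds~$s$ in absolute value with probability at most~$\epsilon$. For fixed $b_1,\dots,b_j$, the map $a\mapsto(1-b_1)\cdots(1-b_j)c(a)$ is a real cocycle that is tight on cyclic subgroups. So we may apply the first paragraph $m$ times, and obtain $\mu\{\,|c(a)|>4^ms\,\}\le\epsilon$ for all~$a$.
\end{proof}

\begin{cor}\label{scalar}
Let $c$ be a real cocycle over an ergodic $A$-space, tight on every cyclic subgroup. Suppose that, for each small $T\subset\Omega$, we can write $c=\sum_{\omega\notin T}c_\omega$, where $c_\omega$ is a real cocycle that is tight on~$A_\omega$. Then $c$ is tight.
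\end{cor}

\begin{proof}
By the first rule, the list $(A_\omega)_{\omega\notin T}$ kills~$c$ whenever $T$ is small.

Choose any element $\omega(S)$ from each large set~$S$. The set $T$ of elements that are never chosen is small, since otherwise $\omega(T)$ would be a chosen element of~$T$. So the list $(A_{\omega(S)})_S$ kills~$c$. This holds for every choice, so the second rule shows that $(A_S)_S$ kills~$c$.

By Lemma~\ref{ring}, $A=A_SC_S$ for some finitely generated subgroup~$C_S$. Since $C_S$ is a finite product of cyclic groups, $c$ is tight on it, so $(C_S)$ kills~$c$. The second rule now shows that $(A,\dots,A)$ kills~$c$, and Lemma~\ref{differences} applies.
\end{proof}

\begin{prop}\label{common}
We have $E[U_{12}]=E[A]$.
\end{prop}

\begin{proof}
Let $E_1=E[A]$, and define $E_2$ by $E_2/E_1=(E/E_1)[A]$. Both are $P$-invariant. For $f\in R$, put
$$W_f=\bigl(E[A_f]\cap E_2\bigr)/E_1 .$$
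This bundle is $A$-invariant, and $W_f=e_{23}(f)^{-1}W_0$. By Corollary~\ref{meets}, applied to the subbundle $E[U_{12}]/E_1$ of $E/E_1$, it suffices to show $W_0=0$.

Suppose $W_0\ne0$ on a set of measure $\delta>0$. Then the same is true of every~$W_f$. In Notation~\ref{omega}, take $\ell$ with $d\,2^{-\ell}<\delta$, and write $W_\omega$ for $W_{f_\omega}$.

\step{1}{For some $\omega_0$, there is an $A$-invariant set $X_0$ of positive measure on which $W_{\omega_0}\ne0$ and}
\begin{equation}\label{stable}
W_{\omega_0}\subset\sum_{\omega\notin T}W_\omega\qquad\text{for every small } T\subset\Omega. \tag{$*$}
\end{equation}
Fix $x\in X$. Starting from~$\Omega$, delete a small set of indices whenever doing so lowers the dimension of the sum of the remaining spaces $(W_\omega)_x$. This happens at most $d$ times, and every index that survives satisfies \eqref{stable} at~$x$. So at most $d\,2^{-\ell}|\Omega|$ indices fail \eqref{stable} at~$x$. On the other hand, the average number of indices with $(W_\omega)_x\ne0$ is $\delta|\Omega|$, which is larger. The claim follows.

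\step{2}{Reduction to real cocycles.}
Shrink $X_0$ so that $E_1$, $E_2$ and all the $W_\omega$ have constant dimension on it. By \ref{amenable}(2), there is an extension $\widehat X$ of the $A$-space~$X_0$ over which $E_1$ and $E_2/E_1$ have invariant frames. Fix a measurable linear lifting $\xi\mapsto\widetilde\xi$ from $E_2/E_1$ to~$E_2$. For an invariant section $\xi$ of $E_2/E_1$ over~$\widehat X$, put
$$c_\xi(a)=a\widetilde\xi-\widetilde\xi .$$
This is a section of~$E_1$, and its coordinates are real cocycles of~$A$. They depend linearly on~$\xi$, with $A$-invariant functions as scalars. They are tight on cyclic subgroups, by Assumption~\ref{ell}. If $\xi$ is a section of~$W_\omega$, then $\widetilde\xi$ is a section of the pullback of $E[A_\omega]$, so they are also tight on~$A_\omega$.

\step{3}{Conclusion.}
Since $W_\omega$ is an invariant subbundle of a bundle with an invariant frame, it has an invariant frame over~$\widehat X$. Let $\xi$ belong to the frame of $W_{\omega_0}$. For each small~$T$, use \eqref{stable} to write $\xi=\sum_{\omega\notin T}\xi_\omega$, where $\xi_\omega$ is an invariant section of~$W_\omega$. Then $c_\xi=\sum_{\omega\notin T} c_{\xi_\omega}$.

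By \ref{amenable}(3), the tightness assertions of Step~2 for these finitely many cocycles are expressed by countably many coboundary equations. So they hold on almost every $A$-ergodic component of~$\widehat X$. By Corollary~\ref{scalar}, $c_\xi$ is tight on~$A$ over almost every component. By dominated convergence, it is tight over~$\widehat X$. This means that $\widetilde\xi$ has a tight $A$-orbit.

These sections $\widetilde\xi$, together with~$E_1$, span the pullback of $E[A_{\omega_0}]\cap E_2$. So $A$ is bounded on this bundle over~$X_0$. Hence the bundle equals~$E_1$ there, which contradicts $W_{\omega_0}\ne0$.
\end{proof}

\begin{cor}\label{invariant}
The subbundle $E[U_{ij}]$ does not depend on $(i,j)$. It is $\Gamma$-invariant, and it is nonzero wherever $E$ is.
\end{cor}

\begin{proof}
Permuting the indices in the proposition gives $E[U_{ij}]=E[U_{ik}]$. The isomorphism $e_{ij}(r)\mapsto e_{ji}(-r)$ from $\St_n(R)$ to $\St_n(R^{\mathrm{op}})$ then gives $E[U_{ji}]=E[U_{ki}]$. Since $n\ge3$, all these subbundles coincide. So the common subbundle is invariant under every~$U_{ij}$. It is nonzero by Proposition~\ref{nonzero}.
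\end{proof}

It remains to pass from the subgroups $U_{ij}$ to all of~$\Gamma$. The next proof adapts the argument of Shalom \cite{Sh} and Mimura \cite{Mi}. We use probability densities in place of fixed points, so that no moment condition is needed.

\begin{prop}\label{synthesis}
Assume $X$ is ergodic. Let $H$ be a noncompact, Zariski connected, adjoint, simple real algebraic group, with Lie algebra~$\mathfrak h$. If $\kappa\colon\Gamma\times X\to H$ is a Zariski dense cocycle, then the bundle $E=X\times\mathfrak h$ does not satisfy Assumption~\ref{ell}.
\end{prop}

\begin{proof}
Suppose it does. Because $\mathfrak h$ is simple, \ref{hull}(2) shows that $E$ has no invariant subbundles other than $0$ and~$E$. So Corollary~\ref{invariant} shows that every $U_{ij}$ is bounded on~$E$.

For $k\in\{1,n-1\}$, define
\begin{align*}
V_k^+&=\langle\,U_{ij}\mid i\le k<j\,\rangle,\qquad V_k^-=\langle\,U_{ij}\mid j\le k<i\,\rangle,\\
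\Lambda_k&=\langle\,U_{ij}\mid i,j\le k\ \text{ or }\ i,j>k\,\rangle .
\end{align*}
The groups $V_k^\pm$ are abelian, bounded on~$E$, and normalized by~$\Lambda_k$. The commutator relations show that $\langle V_k^+,V_k^-\rangle=\Gamma=\langle\Lambda_1,\Lambda_{n-1}\rangle$.

Let $Y$ be the symmetric space of~$H$. The diagonal action of~$\Gamma$ on $X\times Y\times Y$ preserves the product of~$\mu$ with the Riemannian volumes. Let $\mathcal C_k$ be the convex set of square-integrable densities $p(x,y,y')$ of measures over~$\mu$, such that the $(x,y)$-marginal is $V_k^+$-invariant and the $(x,y')$-marginal is $V_k^-$-invariant.

The set $\mathcal C_k$ is nonempty. Indeed, \ref{amenable}(1) provides $V_k^\pm$-invariant measures over~$\mu$ on $X\times Y$. Averaging them over unit balls gives bounded invariant densities, and we take the product of these. Choose a continuous, increasing, unbounded function $\psi\ge0$ that grows so slowly that
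$$\Phi(p)=\int\Bigl(p^2+\psi\bigl(\dist(y,y')\bigr)\,p\Bigr)$$
is finite at some point of~$\mathcal C_1$ and at some point of~$\mathcal C_{n-1}$. The functional $\Phi$ is $\Gamma$-invariant.

\step{1}{If $p_j\in\mathcal C_k$ and $\Phi(p_j)$ is bounded, then the projections of the $p_j$ to $Y\times Y$ are tight.}
Let $\nu$ be a subsequential limit on $X\times\overline Y\times\overline Y$. The distance $\dist(y,y')$ is bounded in probability, and sequences at bounded distance have the same limit in $\partial Y$. So $\nu$ is concentrated on the set where either $y,y'\in Y$ or $y=y'\in\partial Y$. Hence the two marginals of~$\nu$ have the same restriction to $X\times\partial Y$. This restriction is invariant under both $V_k^+$ and $V_k^-$, so it is $\Gamma$-invariant. By ergodicity, it projects to a multiple of~$\mu$. By Corollary~\ref{nomeasure}, it is zero. So no mass escapes.

\step{2}{$\Phi$ has a unique minimizer $p_k$ on~$\mathcal C_k$, and $\Lambda_k$ fixes it.}
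We have
$$\Phi\Bigl(\frac{p+q}2\Bigr)=\frac{\Phi(p)+\Phi(q)}2-\frac14\|p-q\|_2^2 .$$
So a minimizing sequence converges in~$L^2$, and there is at most one minimizer. By Step~1, the sequence also converges in~$L^1$, so its limit is in~$\mathcal C_k$. By Fatou's Lemma, the limit is a minimizer. Since $\Lambda_k$ preserves both $\mathcal C_k$ and~$\Phi$, it fixes~$p_k$.

\step{3}{We have $p_1=p_{n-1}$.}
Write $\{1,n-1\}=\{k,l\}$, with $\Phi(p_k)\le\Phi(p_l)$. The first marginal of~$p_k$ is invariant under $\Lambda_kV_k^+$. This group contains every $U_{ij}$ with $i<j$, so it contains~$V_l^+$. Likewise, the second marginal is $V_l^-$-invariant. So $p_k\in\mathcal C_l$, and uniqueness gives $p_k=p_l$.

\medskip
Thus $p_1$ is fixed by $\langle\Lambda_1,\Lambda_{n-1}\rangle=\Gamma$. Its first marginal contradicts Corollary~\ref{nomeasure}.
\end{proof}

\begin{cor}\label{compact}
Assume $X$ is ergodic, and let $\kappa$ be a cocycle into a real algebraic group $Z\subset\GL_d(\real)$, for which every $e_{ij}(r)$ is elliptic. Then $\kappa$ is cohomologous, in~$Z$, to a cocycle into a compact subgroup.
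\end{cor}

\begin{proof}
We may assume $\kappa$ is Zariski dense in a subgroup $H$ of~$Z$. If $H$ is not amenable, then its Zariski identity component has a noncompact, adjoint, simple quotient. By \ref{hull}(1), we obtain a Zariski dense cocycle into this quotient, over a finite ergodic extension of~$X$. Ellipticity is preserved by extensions, changes of frame, and homomorphisms of the target. This contradicts Proposition~\ref{synthesis}. So $H$ is amenable, and \ref{T}(1) and \ref{hull}(4) complete the proof.
\end{proof}

\section{The remaining proofs}\label{remaining}

We now construct the homomorphism of Theorem~\ref{main}, and then prove Corollaries \ref{main-cor} and~\ref{manifold}.

\subsection{Proof of the general case of Theorem~\ref{main}}\label{general}

We work under the hypotheses of Theorem~\ref{main}. Let $\St_n(R)$ act on $E=X\times\real^d$ by~$\alpha$, through $\EL_n(R)$ if that is the given group.

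\begin{prop}\label{alltame}
Every $e_{ij}(r)$ is tame.
\end{prop}

\begin{proof}
Conjugates and inverses of tame automorphisms are tame. Each $e_{ij}(1)$ is conjugate to $e_{12}(\pm1)$ by a product of elements $e_{kl}(1)e_{lk}(-1)e_{kl}(1)$, so it is tame. For distinct $i,j,k$, its conjugate
$$e_{jk}(r)^{-1}\,e_{ij}(1)\,e_{jk}(r)=e_{ij}(1)\,e_{ik}(r)$$
is also tame, and commutes with $e_{ij}(1)^{-1}$. So $e_{ik}(r)$ is tame, by \ref{BDT}(3).
\end{proof}

\begin{notation}
Write $e_{ij}(r)=\exp\bigl(N_{ij}(r)\bigr)S_{ij}(r)$, as in Lemma~\ref{BDT}.
\end{notation}

\begin{prop}\label{relations}
Each $N_{ij}(r)$ is additive in~$r$, and
\begin{align*}
[N_{ij}(r),N_{kl}(s)]&=0&&(j\ne k,\ i\ne l),\\
[N_{ij}(r),N_{jk}(s)]&=N_{ik}(rs)&&(i\ne k).
\end{align*}
Furthermore, every $S_{ij}(r)$ commutes with every $N_{kl}(s)$.
\end{prop}

\begin{proof}
Additivity and the first relation follow from \ref{BDT}(3). For the second, let $T=e_{ij}(r)$. Then $T\,e_{jk}(s)\,T^{-1}=e_{ik}(rs)\,e_{jk}(s)$, so \ref{BDT}(2) and~(3) give
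$$T\,N_{jk}(s)\,T^{-1}=N_{jk}(s)+N_{ik}(rs).$$
Since $T$ commutes with $N_{ik}(rs)$, we may apply \ref{BDT}(1) on $\End E$, with $v=N_{jk}(s)$. This yields the second relation.

In the same way, $T\,N_{ki}(s)\,T^{-1}=N_{ki}(s)-N_{kj}(sr)$, and $T$ commutes with $N_{kl}(s)$ when $k\ne j$ and $l\ne i$. Comparing with the relations, we see that $T$ and $\exp N_{ij}(r)$ conjugate $N_{kl}(s)$ to the same section whenever $(k,l)\ne(j,i)$. So $S_{ij}(r)$ commutes with all these sections. It then also commutes with $N_{ji}(s)=[N_{jk}(s),N_{ki}(1)]$.
\end{proof}

\begin{prop}\label{constant}
After a change of frame, every $N_{ij}(r)$ is constant, and
$$\alpha(\gamma,x)=\sigma(\gamma)\,\kappa(\gamma,x).$$
Here $\sigma$ is a homomorphism of $\St_n(R)$ with $\sigma(e_{ij}(r))=\exp N_{ij}(r)$, and $\kappa$ is a cocycle into a compact subgroup $K$ of the centralizer of the image of~$\sigma$.
\end{prop}

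\begin{proof}
By Proposition~\ref{relations}, the sections $\exp N_{ij}(r)$ satisfy the Steinberg relations. So they define a homomorphism $\sigma$ from $\St_n(R)$ to the invertible sections of $\End E$. Put $S(\gamma)=\sigma(\gamma)^{-1}\gamma$. If $S(\gamma)$ commutes with all the $N_{ij}(r)$, then
$$S(\gamma\gamma')=\sigma(\gamma')^{-1}S(\gamma)\,\gamma'=S(\gamma)\,S(\gamma').$$
By induction on word length, $S$ is therefore an action that commutes with all the $N_{ij}(r)$. Let $\kappa$ be its cocycle.

Consider the finite tuple of matrices $N_{ij}(t)(x)$, where $t$ runs over $1$ and the generators of~$R$. It is a $\kappa$-equivariant function of~$x$, for the conjugation action of $\GL_d(\real)$. Since $\Gamma$ is ergodic, \ref{hull}(2) makes it constant after a change of frame. Each $N_{ij}(r)$ is a fixed Lie polynomial in this tuple, so it is constant too. Now $\sigma$ is an ordinary homomorphism, and $\kappa$ takes values in the centralizer $Z$ of its image.

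The automorphisms $S(e_{ij}(r))=S_{ij}(r)$ are elliptic. So Corollary~\ref{compact} moves $\kappa$ into a compact group, by a change of frame with values in~$Z$. Such a change does not affect~$\sigma$.
\end{proof}

This proves the theorem for $\St_n(R)$. To descend to $\EL_n(R)$, and for later use, we need some information about~$\sigma$. The following lemma is of a well-known kind (cf.~\cite{KS,Ra,She}).

\begin{lem}\label{structure}
Let $\sigma$ be as in Proposition~\ref{constant}.
\begin{enumerate}
\item If $z$ is in the kernel of $\St_n(R)\to\EL_n(R)$, then $\sigma(z)$ is unipotent.
\item If $\sigma$ is nontrivial, then $d\ge n\cdot m(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
The real Lie algebra $\mathfrak g$ generated by the $N_{ij}(r)$ is perfect. So, if it is nonzero, it acts nontrivially on some composition factor of~$\real^d$. It therefore suffices to assume that $\mathfrak g$ is nonzero and acts irreducibly, and to show that $\sigma$ factors through $\EL_n(R)$ and that $d\ge n\cdot m(R)$. In this case $\mathfrak g$ is semisimple.

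Extend $N_{ij}$ linearly to $R\otimes\real$. The relations show that its kernel is a two-sided ideal that does not depend on $(i,j)$. Let $B$ be the quotient by this ideal, a nonzero, finite-dimensional real algebra. Let $\mathfrak s$ be the real Lie algebra presented by symbols $\mathbf n_{ij}(b)$, linear in $b\in B$, with the relations of Proposition~\ref{relations}. It is perfect, and it maps onto both $\mathfrak g$ and $\mathfrak{sl}_n(B)=[\mathfrak{gl}_n(B),\mathfrak{gl}_n(B)]$.

The kernel of the latter map is central (cf.~\cite{KL}). Indeed, each bracket $[\mathbf n_{ij}(a),\mathbf n_{ji}(b)]$ normalizes every $\mathbf n_{kl}(B)$, so $\mathfrak s$ is spanned by the symbols and these brackets. An element of the kernel is thus a sum of such brackets. It commutes with the symbols, because $\mathbf n_{kl}(B)$ injects into $\mathfrak{sl}_n(B)$.

It follows that the matrices with entries in the Jacobson radical of~$B$ pull back to a nilpotent ideal of~$\mathfrak s$. Its image in~$\mathfrak g$ is zero, so the radical is zero. Thus $B$ is a product of algebras $M_q(D)$, where $D$ is $\real$, $\mathbb C$, or~$\mathbb H$. Then $\mathfrak{sl}_n(B)$ is the sum of the simple Lie algebras $\mathfrak{sl}_{nq}(D)$, so it has no nontrivial perfect central extension. Hence $\mathfrak s=\mathfrak{sl}_n(B)$.

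Our representation of~$\mathfrak s$ integrates to the product of the groups $\SL_{nq}(D)$. So $\sigma$ factors through $\EL_n(R)\to\EL_n(B)$. Finally, since $nq\ge3$, every nontrivial real representation of $\mathfrak{sl}_{nq}(D)$ has dimension at least $nq\dim_\real D$. Also, $q\dim_\real D\ge m(R)$, because $R$ acts on~$D^q$.
\end{proof}

Now suppose $\Gamma=\EL_n(R)$, and let $z$ be in the kernel of $\St_n(R)\to\Gamma$. Since $z$ acts trivially on~$E$, we have $\sigma(z)\kappa(z,x)=1$. So $\sigma(z)$ is a unipotent element of the compact group~$K$, and is therefore trivial. Thus $\sigma$ and~$\kappa$ descend to~$\Gamma$, and Theorem~\ref{main} is proved. \qed

\subsection{Proof of Corollary~\ref{main-cor}}

Choose a section $s$ of $\EL_n(R)\to\EL_n(R)/\Gamma$ with $s(\Gamma)=1$, and put $b(\gamma,y)=s(\gamma y)^{-1}\gamma\,s(y)\in\Gamma$. Then $\EL_n(R)$ acts ergodically on $(\EL_n(R)/\Gamma)\times X$, by $\gamma(y,x)=(\gamma y,\,b(\gamma,y)x)$. The cocycle $\alpha(b(\gamma,y),x)$ is integrable, and its restriction to~$\Gamma$ over $\{\Gamma\}\times X$ is~$\alpha$. So we may assume $\Gamma=\EL_n(R)$.

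Pull $\alpha$ back along $\SL_n(\integer)\to\Gamma$. Theorem~\ref{FM} applies on almost every ergodic component of $\SL_n(\integer)$. By Fisher, Morris and Whyte \cite[\S4]{FMW}, the homomorphism $\sigma_x$ and the change of frame $\phi$ that it provides can be chosen to depend measurably on the component. Put
$$N(x)=\phi(x)\,\log\bigl(\sigma_x(e_{12}(1))\bigr)\,\phi(x)^{-1}.$$
This is nilpotent, and it satisfies Definition~\ref{tame-def} for $\gamma=e_{12}(1)$ on almost every component. By dominated convergence, it does so on~$X$. So Theorem~\ref{main} applies. \qed

\subsection{Proof of Corollary~\ref{manifold}}

We use the following result.

\begin{thm}[{Lee--Miller \cite[Thm.~1.4]{LM}}]\label{LM}
Let a countable group with property $(T)$ act by $C^\infty$ diffeomorphisms on a closed, connected manifold of dimension at least two, preserving a Borel probability measure~$\mu$. If it preserves a $\mu$-measurable Riemannian metric, then it preserves a $C^\infty$ Riemannian metric. \qed
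\end{thm}

If $M$ is a circle, replace it with $M\times S^1$, with trivial action on the second factor. So we may assume $2\le\dim M<n\cdot m(R)$. Choose an ergodic invariant measure~$\mu$. In a Borel frame that is orthonormal for a smooth metric, the derivative cocycle is integrable. Apply Corollary~\ref{main-cor}. By \ref{structure}(2), the homomorphism $\sigma$ is trivial, so $\Gamma$ preserves a $\mu$-measurable Riemannian metric. By Theorems \ref{T}(1) and~\ref{LM}, the action is given by a homomorphism from~$\Gamma$ to a compact Lie group.

By inducing, it now suffices to show that every finite-dimensional unitary representation $\tau$ of $\St_n(R)$ has finite image. The closure of $\tau(\langle U_{12},U_{23}\rangle)$ is a compact nilpotent Lie group, so its identity component is abelian. Let $q$ be its number of components. Then $\tau(e_{12}(qr))$ commutes with $\tau(e_{23}(q))$, so $\tau(e_{13}(q^2r))=1$ for all $r\in R$. Thus $\tau(U_{13})$ is an abelian group of unitary matrices of bounded exponent, so it is finite.

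The Steinberg relations show that $J=\{\,r\mid\tau(e_{ij}(r))=1\,\}$ is a two-sided ideal that does not depend on $(i,j)$. We have just seen that $R/J$ is finite. The representation $\tau$ factors through $\St_n(R/J)$, and the Steinberg group of a finite ring is finite for $n\ge3$ \cite{KS}. \qed

\end{document}
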